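\documentclass{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Corollary}[subsection]{Corollary}
\newtheorem{Proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{Example}[subsection]{Example}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathrm X}
\newcommand{\C}{\mathrm C}
\renewcommand{\H}{\mathrm H}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Nm}{\mathrm N}
\newcommand{\cor}{\mathrm{cor}}
\newcommand{\cd}{\mathrm{cd}}
\newcommand{\Et}{E\{\!\{t\}\!\}}

\begin{document}

\title[Infinite Cyclic Length]{Infinite Cyclic Length over Fields of\\ Brauer Dimension One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n$ be divisible by $8$ or by the square of an odd prime. We construct a field
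of Brauer dimension one, and a division algebra of degree $n$ over it that is not
Brauer equivalent to a tensor product of cyclic algebras of degree dividing $n$.
For any other $n$, such an example in characteristic zero would yield a noncyclic
algebra of prime degree. The fields are two-dimensional local fields, and they
carry noncrossed products. We also prove that $\Br(\Q(x,y))$ is not generated by
cyclic algebras, even of unrestricted degree.
\end{abstract}
\maketitle

\section{Introduction}

The \emph{Brauer dimension} of a field compares index with period, and its
\emph{cyclic length} counts the cyclic algebras needed to write down a Brauer class.
The first is at most the second, and for local and global fields both equal one.
Brussel \cite{Br19} found that they can differ: $\Q_2((t))$ has Brauer dimension one
and cyclic length two, with noncyclic division algebras of degree $2^r$ for all $r\ge2$.
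How large can the gap be, and does it occur at odd primes?
We prove that it can be infinite, at every prime.

We follow the terminology of \cite{Br19}. Brauer dimension one means that
$\Br(K)\neq0$ and that period equals index throughout $\Br(K)$.
The \emph{$n$-cyclic length} is the least $d$ such that every class of period $n$
is a sum of $d$ cyclic classes of degree $n$, and is infinite if no $d$ works.
The cyclic length is the supremum over $n$.

Behind this definition lie two old questions. Albert asked whether ${}_n\Br(K)$
is generated by cyclic algebras of degree dividing $n$ (\cite[p.~126]{Al36},
\cite[Problem 3.1]{ABGV}), and Amitsur asked whether $\Br(K)$ is generated by cyclic
algebras at all (\cite[Question 2]{Am82}). Albert's question has a positive answer when
$\mu_n\subset K$ \cite{MS83}, and when $n$ divides $30$ (see \cite{Me83}, \cite{Mz08}).
For odd prime powers $n$, Merkurjev \cite{Me86} proved that corestrictions of symbols from
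$K(\mu_n)$ generate. We know of no earlier counterexample to either question.

Fields of Brauer dimension one that are Henselian for a discrete valuation were
characterized by Chipchakov \cite{Ch22}, and include all two-dimensional local fields.
Over $\Q_p((t))$, every division algebra is cyclic when $p$ or the degree is odd \cite{Br19}.
Noncrossed products of all degrees divisible by $8$ or by the square of an odd prime were
constructed by Amitsur \cite{Am72}. Whether noncrossed products exist over a field of
cohomological dimension two is \cite[Problem 2.3]{ABGV}.

In this paper we work in mixed characteristic. Put $E=\Q_p(p^{1/(p-1)})$ for odd $p$,
and $E=\Q_2(\sqrt3)$ for $p=2$. The two-dimensional local field $\Et$ has Brauer
dimension one. We prove that its $n$-cyclic length is infinite whenever $n$ is divisible
by $p^2$, or by $8$ if $p=2$ (Theorem~\ref{main}). Thus Albert's question has a negative answer,
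and it also fails over $\Q(t)$. Our algebras of degree $p^r$ are noncrossed products for
$r\ge2$ when $p$ is odd, and for $r\ge4$ when $p=2$ (Theorem~\ref{noncrossed}); for odd $p$
the center can be chosen of cohomological dimension two. A single field of Brauer dimension
one serves for all $n$ at once (Corollary~\ref{single}), and the range of $n$ cannot be
enlarged unless some division algebra of prime degree is noncyclic (Proposition~\ref{sharp}).
Finally we answer Amitsur's question negatively over $\Q(x,y)$ (Theorem~\ref{anydegree}).
We do not decide whether that stronger failure, or a noncrossed product of degree $8$,
can occur in Brauer dimension one.

As in \cite{Br95} and \cite{Br19}, the obstruction comes from cyclic extensions that do not
embed in larger ones. Restrictions of this kind over imperfect residue fields were studied by
Miki \cite{Mi74} and Kurihara \cite{Ku87}. The classes we use are among Merkurjev's generators,
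and we detect them with a tame symbol at the residue characteristic.

\section{Notation and Background}

\subsection{For Fields of Characteristic Zero}\label{general}
Write $\X(K)=\H^1(K,\Q/\Z)$, and $K(\theta)$ for the cyclic extension cut out by
$\theta\in\X(K)$. The \emph{cyclic class} $(\theta,b)\in\Br(K)$, whose degree is the order of $\theta$,
is bilinear in $\theta$ and $b\in K^\times$. It vanishes exactly when $b$ is a norm
from $K(\theta)$, and every class split by $K(\theta)$ has this form.
These facts and the projection formula for corestriction can be found in \cite{GS}. Let
\[\C_n(K)=\langle(\theta,b): n\theta=0,\ b\in K^\times\rangle\subset{}_n\Br(K).\]
If some class of period $n$ lies outside $\C_n(K)$, the $n$-cyclic length is infinite.
The $p$-primary component of $\C_n(K)$ is $\C_{p^r}(K)$, where $p^r$ is the $p$-part of $n$.

Fix primitive roots of unity with $\zeta_{mn}^m=\zeta_n$, and put $K_n=K(\mu_n)$.
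If $\mu_n\subset K$, identifying $\zeta_n$ with $1/n$ attaches to each $a\in K^\times$ a
Kummer character $\chi_a\in{}_n\X(K)$, and we put $(a,b)_n=(\chi_a,b)$.
Then $(n/m)(a,b)_n=(a,b)_m$ for $m\mid n$. An automorphism with
$\sigma\zeta_n=\zeta_n^j$ satisfies
\[\sigma\chi_a=j^{-1}\chi_{\sigma a},\qquad \sigma(a,b)_n=j^{-1}(\sigma a,\sigma b)_n.\]
The Merkurjev--Suslin theorem \cite{MS83} states that
$\mathrm K_2(K)/n\to\H^2(K,\mu_n^{\otimes2})$ is bijective. When $\mu_n\subset K$, it follows that
$\{a,b\}\mapsto(a,b)_n$ identifies $\mathrm K_2(K)/n$ with ${}_n\Br(K)$.

For a character $\psi$ of a profinite group $G$, let $\beta\psi\in\H^2(G,\Z/2)$ be its image under the
connecting map for multiplication by $2$ on $\Q/\Z$. Thus $\beta\psi=0$ exactly when
$\psi$ is twice a character. For $\psi\in\X(K)$ we have $\beta\psi=(\psi,-1)$ in ${}_2\Br(K)$,
since both are the reduction modulo $2$ of the class of $\psi$ in $\H^2(K,\Z)$.

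\subsection{For Discretely Valued Fields}\label{dvf}
Let $(K,v)$ be a discretely valued field of characteristic zero, not necessarily complete,
with residue field $k$ of characteristic $p$. Set
\[q=\begin{cases}p&\text{if $p$ is odd}\\4&\text{if $p=2$}\end{cases}\qquad
K'=K_q,\qquad \Delta=\Gal(K'/K),\qquad \pi=1-\zeta_q.\]
Define $\omega:\Delta\to\F_p^\times$ by $\sigma\zeta_p=\zeta_p^{\omega(\sigma)}$.
We say that $K$ \emph{satisfies $(*)$} if
\begin{enumerate}
\item $k$ is imperfect;
\item $\Delta\ne1$, and $v$ extends to $K'$ with a separable residue extension $k'/k$ of degree $[K':K]$;
\item $\pi$ is a uniformizer of $K'$.
\end{enumerate}
Assume this. Then the extension of $v$ to $K'$ is unique and unramified, and $\Delta=\Gal(k'/k)$.
If $n=p^r\ge q$, then $1-\zeta_n$ is a root of the Eisenstein polynomial
$(1-T)^{n/q}-\zeta_q$. So $K_n/K'$ is totally ramified of degree $n/q$, with uniformizer
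$1-\zeta_n$, and
\[\Nm_{K_n/K'}(1-\zeta_n)=\pi.\]
Restriction to $K'$, the Merkurjev--Suslin isomorphism, and the tame symbol together
define a homomorphism
\[\partial:{}_p\Br(K)\longrightarrow{}_p\Br(K')\simeq\mathrm K_2(K')/p\longrightarrow k'^\times/k'^{\times p}.\]
The last map sends $(a,b)_p$ to the residue of $b^{v(a)}a^{-v(b)}$; the usual sign is a $p$-th power.

For $\chi\in{}_p\X(K)$, let $a_\chi\in K'^\times$ be an element whose Kummer character is $\chi_{K'}$.
When $p=2$ we take $a_\chi\in K^\times$ with Kummer character $\chi$.
If $p\mid v(a_\chi)$ we may take $a_\chi$ to be a unit. Its residue
$\bar a_\chi\in k'^\times/k'^{\times p}$ then depends only on $\chi$, and
\begin{equation}\label{tame}
\partial(\chi,b)=\bar a_\chi^{\,-v(b)}.
\end{equation}

\subsection{For Complete Fields}\label{complete}
Given a discretely valued field and an extension of its residue field, there is a complete
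discretely valued extension with ramification index one and that residue field
\cite[Theorem 29.1]{Mat}. The standard field $\Et$ is such an extension of the field $E$ of the
introduction, with residue field $\F_p((t))$.

Let $K$ be complete of characteristic zero, with residue field $k$ of characteristic $p$ and
$[k:k^p]=p$. Then $\Br(k)$ embeds in $\Br(K)$. We use two further results.
\begin{enumerate}
\item If $k$ is a local field, or if $\Br(k)=0$, then period equals index in $\Br(K)$.
These are special cases of Chipchakov's criterion \cite[Corollary 2.5]{Ch22}.
\item If every finite extension of $k$ has trivial Brauer group, then $\cd(K)=2$.
The equality $\cd_p(K)=2$ is due to Kato \cite{Ka82}, and the bound at the other primes is
\cite[II.4.3]{Se}.
\end{enumerate}

\section{Results}

\begin{Proposition}\label{fields}
The following fields satisfy $(*)$.
\begin{enumerate}
\item[(a)] Any complete discretely valued extension of $E$ with ramification index one whose
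residue field is imperfect and does not contain $\F_{p^2}$; in particular $\Et$.
\item[(b)] The field $\Q(t)$, with a suitable valuation extending the $p$-adic one.
\end{enumerate}
\end{Proposition}

\begin{proof}
(a) For odd $p$ we have $\Q_p(\mu_p)=\Q_p((-p)^{1/(p-1)})$, so $E(\mu_p)=E(\xi)$ with $\xi^{p-1}=-1$.
This $\xi$ lies in $\mu_{p^2-1}$ but not in $\Q_p$. For $p=2$ we have $E(\mu_4)=E(\sqrt{-3})$.
In both cases $E/\Q_p$ is totally ramified of degree $[\Q_p(\mu_q):\Q_p]$, and $E(\mu_q)$ is
its unramified quadratic extension. Hence $\pi$ is a uniformizer of $E(\mu_q)$, and (a) follows.

(b) Give $\Q(\mu_q)(t)$ the Gauss valuation for the coordinate $z=(t-\zeta_q)/(1-\zeta_p)$.
It has uniformizer $\pi$ and residue field $k'=\F_p(\bar z)$. The group $\Delta$ acts on $z$ by
invertible integral affine substitutions, so it preserves the valuation. On $k'$ it acts by
$\bar z\mapsto1+\omega(\sigma)^{-1}(\bar z-1)$ if $p$ is odd, and through $\bar z\mapsto\bar z+1$ if $p=2$.
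This action is faithful, so the restriction of the valuation to $\Q(t)$ satisfies $(*)$, with $k=k'^\Delta$.
\end{proof}

\begin{Proposition}\label{divisible}
Suppose $K$ satisfies $(*)$, and let $\chi\in{}_p\X(K)$.
\begin{enumerate}
\item[(a)] If $p$ is odd, or if $p=2$ and $\chi\in2\X(K)$, then $p\mid v(a_\chi)$.
\item[(b)] If $\chi\in q\X(K)$, then $\bar a_\chi=1$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Write $a=a_\chi$. Suppose $p$ is odd, and choose $\sigma\ne1$ in $\Delta$. Since $\sigma$ fixes
$\chi_{K'}$, we have $\sigma a\equiv a^{\omega(\sigma)}$ modulo $p$-th powers. As $v(\sigma a)=v(a)$ and
$\omega(\sigma)\ne1$, it follows that $p\mid v(a)$. If $p=2$ and $\chi=2\theta$, then
$(a,-1)_2=(\theta,1)=0$. So $a$ is a norm from the unramified quadratic extension $K'$, and $v(a)$ is even.

Now let $\chi=q\theta$. Over $K'$ we have $(a,\zeta_q)_p=(\theta,\zeta_q^q)=0$, so $a$ is a norm from
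$K_{pq}=K'(\zeta_q^{1/p})$. Therefore
\[a=\Nm_{K_{pq}/K'}\bigl((1-\zeta_{pq})^mu\bigr)=\pi^m\,\Nm_{K_{pq}/K'}(u)\]
for a unit $u$, and $m=v(a)$ is divisible by $p$ by (a). Because $K_{pq}/K'$ is totally ramified of degree $p$,
the norm of $u$ has residue $\bar u^p\in k'^{\times p}$.
\end{proof}

\begin{Theorem}\label{main}
Suppose $K$ satisfies $(*)$, and let $n$ be a power of $p$ divisible by $pq$.
Then ${}_n\Br(K)/\C_n(K)$ is infinite.
In particular, $\Et$ has Brauer dimension one, and its $N$-cyclic length is infinite for every
positive integer $N$ divisible by $pq$.
\end{Theorem}

\begin{proof}
Consider the homomorphism
\[\partial_n:{}_n\Br(K)\longrightarrow k'^\times/k'^{\times p},\qquad
\partial_n(\delta)=\partial\bigl((n/p)\delta\bigr).\]
If $n\theta=0$, then $\chi=(n/p)\theta$ lies in ${}_p\X(K)\cap q\X(K)$. By Proposition~\ref{divisible} and
\eqref{tame}, $\partial_n(\theta,b)=\partial(\chi,b)=1$. So $\partial_n$ kills $\C_n(K)$.

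We show that $\partial_n$ has infinite image. This part of the argument needs only $n\ge q$.
For a unit $u\in K'$, put
\[\delta_n(u)=\cor_{K_n/K}(1-\zeta_n,u)_n.\]
The projection formula for $K_n/K'$ gives
\[(n/p)\,\delta_n(u)=\cor_{K_n/K}(1-\zeta_n,u)_p=\cor_{K'/K}(\pi,u)_p.\]
The restriction of this class to $K'$ is $\sum_{\sigma\in\Delta}\omega(\sigma)^{-1}(\sigma\pi,\sigma u)_p$.
Each $\sigma\pi$ is a uniformizer, so
\begin{equation}\label{value}
\partial_n(\delta_n(u))=\prod_{\sigma\in\Delta}(\sigma\bar u)^{\omega(\sigma)^{-1}}.
\end{equation}
Choose $t\in k\smallsetminus k^p$. Since $k'/k$ is separable, $t\notin k'^p$, so there is a derivation
$\nabla$ of $k'$ with $\nabla t=1$. Separability also gives $k'=k(\rho)$ for some $\rho\in k'^p$,
namely the $p$-th power of a primitive element. For $s\in k$, choose $u$ with $\bar u=t+s^p-\rho$.
The logarithmic derivative $f\mapsto\nabla f/f$ is well defined on $k'^\times/k'^{\times p}$, and it sends
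\eqref{value} to $R(t+s^p)$, where
\[R(T)=\sum_{\sigma\in\Delta}\frac{\omega(\sigma)^{-1}}{T-\sigma\rho}.\]
The $\sigma\rho$ are distinct, so $R$ is not constant. As $k$ is infinite, $R(t+s^p)$ takes infinitely many values.
This proves the first assertion.

Finally let $K=\Et$, which satisfies $(*)$ by Proposition~\ref{fields}. Period equals index by
Section~\ref{complete}. Let $n$ be the $p$-part of $N$, and choose $\delta\in{}_n\Br(K)$ with
$\partial_n(\delta)\ne1$. Then $\delta$ has period $n$. Add to it a class of period $N/n$ from
$\Br(k)\simeq\Q/\Z$. The sum has period $N$ and index $N$, and lies outside $\C_N(K)$, because its
$p$-primary component lies outside $\C_n(K)$.
\end{proof}

\begin{Example}
Let $K=\Et$, and let $\rho\in K'$ be a root of unity of order $p^2-1$. For each power $n$ of $p$
divisible by $pq$, the class
\[\cor_{K(\mu_n)/K}(1-\zeta_n,\,t-\rho)_n\]
has $\partial_n$-value $(t-\bar\rho)/(t-\bar\rho^p)$, which is not a $p$-th power in $\F_{p^2}((t))$.
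The smallest cases are a division algebra of degree $8$ over $\Q_2(\sqrt3)\{\!\{t\}\!\}$,
and one of degree $9$ over $\Q_3(\sqrt3)\{\!\{t\}\!\}$.
\end{Example}

\begin{Theorem}\label{noncrossed}
Suppose $K$ satisfies $(*)$. Let $D$ be a $K$-division algebra of degree $n=p^r$ with
$\partial((n/p)[D])\ne1$. Then every subfield of $D$ that is Galois over $K$ has degree at most $p$ if
$p$ is odd, and at most $8$ if $p=2$.
Consequently, if $K$ has Brauer dimension one, it has noncrossed products of period and degree $p^r$
for all $r\ge2$ if $p$ is odd, and for all $r\ge4$ if $p=2$.
\end{Theorem}

\begin{proof}
Put $\varepsilon=(n/p)[D]$ and $f=\partial\varepsilon$. Let $M\subset D$ be Galois over $K$ with group $G$,
necessarily a $p$-group. Set
\[V=\Hom(G,\Z/p)\subset{}_p\X(K),\qquad V_0=\{\chi\in V:p\mid v(a_\chi)\}.\]
If $0\ne\chi\in V$, then $D$ has index $n/p$ over $K(\chi)$. So $K(\chi)$ splits $\varepsilon$, and
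$\varepsilon=(\chi,b)$ for some $b$. If moreover $\chi\in V_0$, then \eqref{tame} shows that $\bar a_\chi$
generates $\langle f\rangle$. Thus $\chi\mapsto\bar a_\chi$ embeds $V_0$ in $\langle f\rangle$.
Hence $|V_0|\le p$, and by Proposition~\ref{divisible} no nonzero element of $V$ lies in $q\X(K)$.
In particular, if $G$ is cyclic then $|G|\le q$.

If $p$ is odd then $V=V_0$, so $G$ is cyclic and we are done.

Suppose $p=2$ and $G$ is not cyclic. Since $[V:V_0]\le2$, we have $V=\langle\chi,\gamma\rangle$ and
$V_0=\langle\chi\rangle$, with $\bar a_\chi=f$ and $v(a_\gamma)$ odd. By Proposition~\ref{divisible},
\begin{equation}\label{heights}
\gamma\notin2\X(K),\qquad\chi+\gamma\notin2\X(K),\qquad\chi\notin4\X(K).
\end{equation}

\emph{Claim.} Let $A$ be a proper abelian quotient of $G$ with character group
$\langle\psi\rangle\oplus\langle\gamma\rangle$, where $\psi=\chi$ or $2\psi=\chi$.
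Then $G$ has a quotient $\tilde A$ of order $2|A|$, lying over $A$, with a character $\theta$ such that
$2\theta\in\{\psi,\gamma,\psi+\gamma\}$.

Indeed, the $2$-group $G$ has a quotient $\tilde A$ that is a central extension of $A$ by $\Z/2$.
It does not split, since $|V|=4$. By the K\"unneth formula its class in $\H^2(A,\Z/2)$ is
\[c=e_1\beta\psi+e_2\beta\gamma+e_3\,\chi\cup\gamma\ne0,\qquad e_1,e_2,e_3\in\{0,1\}.\]
The inflation of $c$ to $\tilde A$ vanishes, hence so does its inflation to $\Br(K)$:
\[e_1(\psi,-1)+e_2(\gamma,-1)+e_3(\chi,a_\gamma)=0.\]
Over $K'$ we have $(\gamma,-1)=0$ and $(\psi,-1)=(2\psi,\zeta_4)$. Here $2\psi\in V_0$ and $\zeta_4$ is a
unit, so $\partial$ kills the first two terms. On the other hand $\partial(\chi,a_\gamma)=f\ne1$.
Therefore $e_3=0$ and $c=\beta(e_1\psi+e_2\gamma)$. Since $c$ vanishes on $\tilde A$, the claim follows.

Suppose $|G|>8$. Apply the claim with $\psi=\chi$. By \eqref{heights}, the resulting character satisfies
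$2\theta=\chi$, so $\tilde A$ is abelian of order $8$, with character group
$\langle\theta\rangle\oplus\langle\gamma\rangle$. Apply the claim again, to this quotient, with $\psi=\theta$.
We obtain $\theta'$ with either $2\theta'=\gamma$ or $4\theta'=\chi$, contrary to \eqref{heights}.
Hence $|G|\le8$.

For the last assertion, take the division algebra underlying a class $\delta\in{}_n\Br(K)$ with
$\partial_n(\delta)\ne1$. Its period is $n$, and so is its degree.
\end{proof}

\begin{Corollary}
For each odd prime $p$ there is a field of characteristic zero, cohomological dimension two, and
Brauer dimension one that has noncrossed products of degree $p^r$ for all $r\ge2$.
\end{Corollary}

\begin{proof}
Lift the Frobenius of $\F_p$ to the absolute Galois group of $\F_p(t)$. The lift generates a
closed subgroup isomorphic to $\hat\Z$. Let $k\subset\F_p(t)_{\mathrm{sep}}$ be the fixed field of the factor
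$\Z_2$. Then $[k:k^p]=p$ and $\F_{p^2}\not\subset k$. Every finite extension of $k$ has absolute Galois
group isomorphic to $\Z_2$ and odd characteristic, hence trivial Brauer group. Let $K$ be a complete
extension of $E$ with ramification index one and residue field $k$. Now apply Section~\ref{complete},
Proposition~\ref{fields}, and Theorem~\ref{noncrossed}.
\end{proof}

The next result combines the primes, by means of the familiar device of a tower of function fields
of generalized Severi--Brauer varieties.

\begin{Corollary}\label{single}
There is a countable field of characteristic zero and Brauer dimension one whose $N$-cyclic length
is infinite for every $N$ divisible by $8$ or by the square of an odd prime.
\end{Corollary}

\begin{proof}
Fix $p$, and give $\Q(t)$ the valuation of Proposition~\ref{fields}(b). Since $\Delta$ acts on
$k'=\F_p(\bar z)$ by affine substitutions, it acts on the completion $\hat k'=\F_p((1/\bar z))$.
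Let $L^{(p)}$ be a complete extension of $\Q(t)$ with ramification index one whose residue field is the
local field $\hat k'^\Delta$. Then $L^{(p)}$ satisfies $(*)$, the residue field of $L^{(p)}(\mu_q)$ is $\hat k'$,
and period equals index over $L^{(p)}$. The maps $\partial$ for $\Q(t)$ and $L^{(p)}$ are compatible, and
$k'^\times/k'^{\times p}$ injects into $\hat k'^\times/\hat k'^{\times p}$, as one sees by differentiating.
By the proof of Theorem~\ref{main}, for each $n=p^r\ge q$ there is $\delta_n\in{}_n\Br(\Q(t))$ whose
restriction to $L^{(p)}$ has nontrivial $\partial_n$-value. This restriction has period $n$, and lies outside
$\C_n(L^{(p)})$ if $n\ge pq$. Put $\delta_2=2\delta_4$.

Let $F$ be a countable extension of $\Q(t)$, equipped with a $\Q(t)$-embedding in every $L^{(p)}$.
Given $\alpha\in\Br(F)$ with $m\alpha=0$, represent $\alpha$ by an algebra of degree divisible by $m$,
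and let $Y$ be its variety of right ideals of reduced dimension $m$. Then $Y$ has a point over an extension
of $F$ exactly when the index of $\alpha$ there divides $m$. So $Y$ has an $L^{(p)}$-point. Being a projective
homogeneous variety with a point, it is rational over $L^{(p)}$, hence over a countable subfield containing $F$.
As $L^{(p)}$ is uncountable, the embedding of $F$ extends to $F(Y)$. This holds for every $p$.

Start from $\Q(t)$ and iterate, arranging that every pair $(\alpha,m)$ appearing at some stage is eventually
treated. The union $F_\infty$ is countable and embeds in every $L^{(p)}$ over $\Q(t)$. Each relation $m\alpha=0$ over
$F_\infty$ holds at a finite stage, so period equals index in $\Br(F_\infty)$. The embeddings show that each
$\delta_n$ has period $n$ over $F_\infty$, and lies outside $\C_n(F_\infty)$ when $n=p^r\ge pq$.
The sum of the $\delta_n$, over the prime powers $n$ exactly dividing $N$, is then a class of period $N$ outside
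$\C_N(F_\infty)$.
\end{proof}

For the remaining $N$, only a noncyclic algebra of prime degree could push the length beyond
Brussel's value of two.

\begin{Proposition}\label{sharp}
Let $K$ have characteristic zero and Brauer dimension one, and let $N$ be divisible neither by $8$ nor by the
square of an odd prime. If every $K$-division algebra of prime degree dividing $N$ is cyclic, then the
$N$-cyclic length of $K$ is at most two. This hypothesis holds whenever $N$ divides $60$.
\end{Proposition}

\begin{proof}
By the Chinese remainder theorem, a sum of cyclic classes of coprime degrees is a cyclic class whose degree is
the product. So it suffices to treat a class $\delta$ of period $4$.

The quaternion class $2\delta\in\H^2(K,\mu_2)$ lifts to $\H^2(K,\mu_4)$, and as a symbol it also lifts to
$\H^2(K,\mu_4^{\otimes2})$. The two corresponding connecting maps differ by cup product with $(-1)$,
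so $2\delta\cup(-1)=0$. By \cite[Theorem 12.2]{MS83}, this means that $-1$ is a reduced norm from the
quaternion algebra, hence a norm from one of its quadratic subfields $K(\chi)$.
Then $\beta\chi=0$, so $\chi=2\theta$ with $\theta$ of order $4$, and $2\delta=2(\theta,b)$ for some $b$.
The class $\delta-(\theta,b)$ has index at most two, so it equals $(\gamma,c)$ with $2\gamma=0$. Thus
\[\delta=(\theta,b/c)+(\theta+\gamma,c).\]
For the last statement, division algebras of degree $3$ are cyclic by Wedderburn \cite{We21}, and those of
degree $5$ by the recent preprint of Belmans and Van den Bergh \cite{BV26}.
\end{proof}

Theorem~\ref{main} leaves open the possibility of using cyclic algebras whose degree exceeds the period.
One more variable rules this out.

\begin{Theorem}\label{anydegree}
Let $F=\Q(x,y)$, and let $p$ be an odd prime. Put $z=x/(1-\zeta_p)$, and let $\lambda$ be a uniformizer
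at $p$ of the subfield of $\Q(\mu_{p^2})$ of degree $p$. Then
\[\delta=\cor_{F(\mu_{p^2})/F}(y-\lambda,\,1-z)_{p^2}\]
is not a sum of cyclic classes of any degrees.
\end{Theorem}

\begin{proof}
Let $\Omega=F(\mu_{p^\infty})$, and let $\kappa:G=\Gal(\Omega/F)\to\Z_p^\times$ be the cyclotomic character,
an isomorphism. We construct a symbol on $\Omega$, and then descend it to $\Br(F)$.

\emph{The symbol.} Let $v$ be the $p$-adic valuation of $\Q(\mu_{p^\infty})$, with $v(p)=1$. Its value group
$\Gamma=\frac1{p-1}\Z[1/p]$ is $p$-divisible. The field $\Q(\lambda)$ is totally ramified at $p$, with
residue field $\F_p$ and Galois group of order $p$. So $v(\sigma\lambda-\lambda)>v(\lambda)=1/p$ for all
$\sigma\in G$. Choose an irrational number $\xi$ with
\[1/p<\xi<v(\sigma\lambda-\lambda)\qquad\text{for all }\sigma\in G.\]
Put $Y=y-\lambda$, and extend $v$ to a valuation $w$ of $\Omega$ by
\[w\Bigl(\sum c_{ij}z^iY^j\Bigr)=\min\,(v(c_{ij})+j\xi).\]
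The value group is $\Gamma\oplus\Z\xi$, and the residue field is $\ell=\F_p(\bar z)$. For $\sigma\in G$, the quotients
$\sigma z/z$ and $\sigma Y/Y$ are units with residues $\kappa(\sigma)^{-1}$ and $1$. Hence $G$ preserves $w$.

Each $g\in\Omega^\times$ can be written $g=c^pY^{m(g)}u$, with $c\in\Q(\mu_{p^\infty})^\times$,
$m(g)\in\Z$, and $u$ a unit. Let $s(g)$ be the class of $\bar u$ in $\ell^\times/\ell^{\times p}$.
Then $m$ and $s$ are well defined homomorphisms, with $m(\sigma g)=m(g)$ and $s(\sigma g)=\sigma s(g)$.
The pairing $s(h)^{m(g)}s(g)^{-m(h)}$ is trivial when $g+h=1$. For either one of $g,h$ is a unit with residue $1$,
or both are units, or $h/g$ is a unit with residue $-1$. Define an endomorphism of $\ell^\times/\ell^{\times p}$ by
\[e(f)=\prod_{\sigma\in\Gal(F_p/F)}(\sigma f)^{\kappa(\sigma)^{-1}},\]
where $F_p=F(\mu_p)$ and exponents are read modulo $p$. We obtain a homomorphism
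\[\varphi:\mathrm K_2(\Omega)\longrightarrow\ell^\times/\ell^{\times p},\qquad
\varphi\{g,h\}=e\bigl(s(h)^{m(g)}s(g)^{-m(h)}\bigr).\]
It has three properties:
\begin{enumerate}
\item[(i)] $\varphi(\sigma\eta)=\varphi(\eta)^{\kappa(\sigma)}$ for $\sigma\in G$;
\item[(ii)] $\varphi\{g,b\}=1$ for $g\in\Omega^\times$ and $b\in F^\times$;
\item[(iii)] $\varphi\{Y,1-z\}\ne1$.
\end{enumerate}
Property (i) holds because $e(\sigma f)=e(f)^{\kappa(\sigma)}$. For (iii), the value is $e(1-\bar z)$, whose
order at $\bar z=1$ is $1$ modulo $p$. For (ii), $s(b)$ is $G$-invariant, so $e(s(b))=1$ since $p>2$.
It remains to see that $p\mid m(b)$. Let $P\in\Q[y]$ be the minimal polynomial of $\lambda$.
Then $w(P)=p\xi$, $w(y)=1/p$, and $w(\Q(x)^\times)\subset\frac1{p-1}\Z$. The elements $y^iP^j$, for $0\le i<p$ and
$j\ge0$, form a $\Q(x)$-basis of $\Q(x)[y]$, and their values are distinct modulo $\frac1{p-1}\Z$.
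Therefore $w(F^\times)\subset\Gamma\oplus p\Z\xi$, which proves (ii).

\emph{Descent.} This step is a form of Merkurjev's description of the Brauer group by generators and
relations \cite{Me86}; we give a proof. Fix $n=p^r$ with $r\ge2$, and put $L=F(\mu_n)$ and $H=\Gal(L/F)$.
Let $\sigma$ be a topological generator of $G$, and $a=\kappa(\sigma)$.
Define $\iota\in\Hom(\mu_n,\Z/n)$ by $\iota(\zeta_n)=1$, so that $\sigma\iota=a^{-1}\iota$. Since
\[\Z_p[H]/(\sigma-a^{-1})=\Z_p/(a^{-|H|}-1)=\Z/n,\]
the map $\tau\mapsto\tau\iota$ gives an exact sequence of Galois modules
\[0\longrightarrow\Z_p[H]\xrightarrow{\ \sigma-a^{-1}\ }\Z_p[H]\longrightarrow\Hom(\mu_n,\Z/n)\longrightarrow0.\]
Twist by $\Z_p(j)$, for $j=1,2$, and take continuous cohomology \cite{Ta76}. Write $B^i=\H^i(L,\Z_p(j))$.
Under Shapiro's isomorphism, multiplication by $\sigma$ on $\Z_p[H]$ becomes the action of $\sigma^{-1}$ on $B^i$.
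With $T=\sigma^{-1}-a^{-1}$ we get an exact sequence
\[B^j\xrightarrow{\ T\ }B^j\xrightarrow{\ \Phi\ }\H^j(F,\mu_n^{\otimes(j-1)})\longrightarrow
B^{j+1}\xrightarrow{\ T\ }B^{j+1},\]
where $\Phi(\eta)=\cor_{L/F}(\eta\cup\iota)$. By Kummer theory and Merkurjev--Suslin,
$\H^j(L,\mu_{p^i}^{\otimes j})=\mathrm K_j(L)/p^i$ for all $i\ge1$, and symbols lift to $B^j$. It follows that
$B^j/p^i=\mathrm K_j(L)/p^i$, and that $B^{j+1}$ is torsion-free. The operator $T$ has a multiple in $\Z_p[H]$ equal to $n$,
because $\Z_p[H]/(T)$ is also $\Z/n$. So $T$ is injective on $B^{j+1}$. Thus $\Phi$ is surjective, with kernel
$TB^j=(\sigma-a)B^j$.

Take $j=2$. By (i), $\varphi$ induces a homomorphism $\varphi_n$ on ${}_n\Br(F)$ with
\[\varphi_n\bigl(\cor_{L/F}(g,h)_n\bigr)=\varphi\{g,h\}\qquad(g,h\in L^\times).\]
Take $j=1$. Then every $\theta\in{}_n\X(F)$ is $\cor_{L/F}\chi_g$ for some $g\in L^\times$, so that
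$(\theta,b)=\cor_{L/F}(g,b)_n$ for $b\in F^\times$. By (ii), $\varphi_n$ kills $\C_n(F)$.

\emph{Conclusion.} Put $L_0=F(\mu_{p^2})$. The residues modulo $n$ that are $1$ modulo $p^2$ sum to $n/p^2$, so
$\cor_{L/L_0}\iota=(n/p^2)\iota$. The projection formula gives $\cor_{L/L_0}(g,h)_n=(g,h)_{p^2}$ for
$g,h\in L_0^\times$. Hence $\delta=\cor_{L/F}(Y,1-z)_n$, and $\varphi_n(\delta)\ne1$ by (iii).
So $\delta\notin\C_{p^r}(F)$ for any $r$. If $\delta$ were a sum of cyclic classes, taking $p$-primary components
would place it in some $\C_{p^r}(F)$.
\end{proof}

\end{document}
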